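\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper, margin=2cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\gb}{\gamma_{\mathrm{ball}}}
\newcommand{\gs}{\gamma_{\mathrm{sym}}}
\newcommand{\pr}[1]{\textup{(\ref{#1})}}

\begin{document}

\title[The strong reverse Minkowski inequality has exponent one quarter]
{The strong reverse Minkowski inequality\\ has exponent one quarter}
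\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the least factor by which a ball in $\R^n$ must be dilated, so that the best volume estimate coming from a sublattice always bounds the number of lattice points in the original ball, is $n^{1/4+o(1)}$. Dadush and Regev asked whether a power of $\log n$ is enough. For arbitrary symmetric convex bodies the least factor is $n^{1/2+o(1)}$.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Let $L\subset\R^n$ be a lattice, not necessarily of full rank, and let $K\subset\R^n$ be a convex body symmetric about the origin. A \emph{lattice subspace} is a subspace $W$ spanned by vectors of $L$. Put
\[
M(K,L):=\max_W\ \frac{\vol(K\cap W)}{\covol(L\cap W)},
\]
where $W$ runs over the lattice subspaces, volumes are taken in $W$, and $W=0$ contributes $1$. Minkowski's theorem in its counting form, applied in each $W$, gives $|K\cap L|\ge M(\frac12K,L)$. A \emph{strong reverse Minkowski inequality} is a bound in the opposite direction, and the dilation that it needs is
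\[
\gamma(K,L):=\inf\{\gamma>0:\ |K\cap L|\le M(\gamma K,L)\}.
\]
We write $\gb(n)$ for the supremum of $\gamma(K,L)$ over all lattices and all centred Euclidean balls in $\R^n$, and $\gs(n)$ for the supremum over all lattices and all symmetric convex bodies in $\R^n$.

Dadush conjectured that a lattice all of whose sublattices have covolume at least $1$ has at most $\exp((\log n)^{O(1)}r^2)$ points of norm at most $r$. Dadush--Regev \cite{DR} studied the consequences of this conjecture, and Regev--Stephens-Davidowitz \cite{RS} proved it. Their reverse Minkowski theorem shows that covolumes determine the Euclidean covering radius up to a power of $\log n$ \cite{DR,RS}, and Reis--Rothvoss \cite{RR} extended this to all convex bodies. Dadush--Regev \cite[\S9]{DR} asked whether covolumes determine the number of lattice points at \emph{every} radius with the same precision, that is, whether
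\begin{equation}\label{eq:question}
\gb(n)\le(\log n)^{O(1)}.
\end{equation}
They showed that this would imply Dadush's conjecture, and they discussed general symmetric bodies in the same section.

The successive minima, through Minkowski's second theorem and Henk's bound \cite{He}, give $\gb(n)\ll n^{1/2}$ and $\gs(n)\ll n$ (compare \cite[\S9]{DR}). The theorem of \cite{RS} does not give \eqref{eq:question}, because it estimates a Gaussian sum, and a ball may contain many lattice points that contribute little to this sum.

We will show that the true order of growth is a power of $n$, and we determine the exponent in both problems. The lower bounds come from sublattices of $\Z^n$.

\begin{theorem}\label{thm:lower}
Let $\varepsilon>0$ and let $n$ be sufficiently large in terms of $\varepsilon$. There are a lattice $L\subseteq\Z^n$ and a number $R>0$ such that, for every $p\in[1,2]$, the body $K=\{x\in\R^n:\|x\|_p^p\le R\}$ satisfies
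\[
|K\cap L|\ \ge\ \exp\bigl(n^{1/2-\varepsilon}\bigr)\,M\bigl(n^{(1/2-\varepsilon)/p}K,\,L\bigr).
\]
\end{theorem}

\begin{theorem}\label{thm:upper}
For $n\ge2$ we have, with absolute implied constants,
\begin{enumerate}
\item\label{thm:upper:ball} $\gb(n)\ll n^{1/4}\log n$,
\item\label{thm:upper:sym} $\gs(n)\ll n^{1/2}(\log n)^{3/2}$.
\end{enumerate}
\end{theorem}

The cases $p=2$ and $p=1$ of Theorem \ref{thm:lower} match these two bounds.

\begin{corollary}\label{cor:main}
As $n\to\infty$,
\[
\gb(n)=n^{1/4+o(1)}\qquad\text{and}\qquad\gs(n)=n^{1/2+o(1)}.
\]
\end{corollary}

In particular \eqref{eq:question} is false. No dilation $n^{a}$ with $a<\frac14$ works for the ball, even if $M$ is also multiplied by $\exp(n^{b})$ with $b<\frac12$. Among all symmetric bodies, the cross-polytope already requires the largest possible exponent.

\medskip

For the upper bounds we use \cite{RS} to split a lattice into a sublattice, on which volume does bound the number of points, and a quotient with few short vectors, which is handled by an elementary argument (Proposition \ref{prop:split}). For the lower bounds we show that $M$ is small on a large ball whenever every large subspace of the span of $L$ involves many coordinates (Proposition \ref{prop:support}). We then need a subspace with this property that nevertheless contains very many short integer vectors. A random system of sparse equations over $\R$, in the manner of Gallager's codes \cite{Ga}, has such a space of solutions, but in far too many variables. We reduce the number of variables by recording only certain marginals of a solution. The main step is Lemma \ref{lem:lift}, which says that this creates no new subspaces of small support. It rests on an expansion theorem of Kalev--Ta-Shma \cite{KT}.

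\section{Preliminaries}\label{sec:prelim}

We write $\|\cdot\|$ for the Euclidean norm and $\|\cdot\|_K$ for the norm with unit ball $K$. Logarithms are natural. The quantity $M(\gamma K,L)$ is non-decreasing in $\gamma$. It does not change if we apply an invertible linear map to both $K$ and $L$, or if we replace $\R^n$ by the span of $L$.

Let $W$ be a lattice subspace and let $P$ be the orthogonal projection onto $W^\perp$. Then $PL$ is a lattice, its lattice subspaces are the spaces $PW'$ for lattice subspaces $W'\supseteq W$ of $L$, and
\begin{equation}\label{eq:covol}
\covol(L\cap W')=\covol(L\cap W)\covol(PL\cap PW').
\end{equation}
If $L$ has full rank, its dual lattice $L^*$ satisfies $\covol(L^*\cap W^\perp)=\covol(L\cap W)/\covol(L)$, and every lattice subspace of $L^*$ is of the form $W^\perp$.

We will use two results from the literature. The first is the reverse Minkowski theorem.

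\begin{theorem}[{\cite[Thm. 1.2]{RS}}]\label{thm:RS}
Let $t=10(\log n+2)$. If $\Lambda$ is a lattice of rank at most $n$ all of whose sublattices have covolume at least $1$, then $\sum_{y\in\Lambda}e^{-\pi t^2\|y\|^2}\le\frac32$.
\end{theorem}

For a standard Gaussian vector $G$ in $\R^n$ put $\ell(K)=\E\|G\|_K$ and $\ell^*(K)=\E\max_{x\in K}\langle x,G\rangle$. The second result consists of Sudakov's inequality and the theorem of Figiel--Tomczak-Jaegermann, Lewis and Pisier.

\begin{theorem}[{see \cite[Ch. 4 and 6]{AGM}}]\label{thm:convex}
There is an absolute constant $C$ such that, for $n\ge2$ and every symmetric convex body $K\subset\R^n$:
\begin{enumerate}
\item\label{thm:convex:cover} for each $\rho>0$, the body $K$ is covered by at most $\exp(C\ell^*(K)^2/\rho^2)$ balls of radius $\rho$,
\item\label{thm:convex:position} some invertible linear image $K'$ of $K$ has $\ell(K')\ell^*(K')\le Cn\log n$.
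\end{enumerate}
\end{theorem}

The \emph{support} $\supp U$ of a subspace $U\subseteq\R^n$ is the set of coordinates that do not vanish identically on $U$. For an integer $k\ge1$ we put
\[
\nu_k(U):=\max\{\dim U':\ U'\subseteq U\ \text{a subspace},\ |\supp U'|\le k\}.
\]
This is the inverse function of the generalized Hamming weights of $U$ \cite{We}.

Let $\pi\colon V\to V'$ be a map of finite sets and let $\mu$ be a function on $V$ with values in a real vector space. Its \emph{marginal} $\pi\mu$ is the function $x'\mapsto\sum_{\pi x=x'}\mu(x)$ on $V'$. A point of a subset $S\subseteq V$ is \emph{isolated in $S$ under $\pi$} if no other point of $S$ has the same image. At most $2(|S|-|\pi S|)$ points of $S$ are not isolated. We write $\delta_x$ for the indicator function of a point $x$.

\section{Upper bounds from Gaussian sums}\label{sec:upper}

In this section $\alpha=\frac12$ if $K$ is a Euclidean ball, and $\alpha=1$ otherwise. We begin with bodies that contain few lattice points.

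\begin{lemma}\label{lem:few}
Let $N=|K\cap L|$ and $\gamma=2(1+\log N)^\alpha$. Then $M(\gamma K,L)\ge N$.
\end{lemma}

\begin{proof}
We may assume $N>1$. Put $h=\lceil\log N\rceil$. Let $v_1,\dots,v_j\in K\cap L$ be linearly independent, let $W$ be their span and let $L'$ be the lattice they generate. Then
\[
\vol(K\cap W)\ge(2/j^\alpha)^j\covol(L').
\]
In general this holds because $K$ contains the convex hull of the $\pm v_i$, of volume $2^j\covol(L')/j!$. For a ball of radius $r$ it holds because $\covol(L')\le r^j$ and $K\cap W$ contains a cube of side $2r/\sqrt j$. Hence for $j\le h$,
\begin{equation}\label{eq:few}
M(\gamma K,L)\ge4^j\,[L\cap W:L'].
\end{equation}

If $K\cap L$ spans a space of dimension at least $h$, we take $j=h$ and use $4^h\ge N$. Otherwise we choose $v_1,\dots,v_j\in K\cap L$ to be a basis of this span with $\covol(L')$ maximal. By Cramer's rule every point of $K\cap L$ has all its coordinates in $[-1,1]$ in this basis, so each coset of $L'$ contains at most $3^j$ of these points. Thus $N\le3^j[L\cap W:L']$, and \eqref{eq:few} applies again.
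\end{proof}

The subspace in the next proposition is a member of the canonical filtration of $L$. This filtration is used in the same way in \cite{RS}, and it is combined with the functionals $\ell$ and $\ell^*$ in \cite{RR}.

\begin{proposition}\label{prop:split}
Let $L\subset\R^n$ have full rank, let $t=10(\log n+2)$ and let $s>0$. There is a lattice subspace $W$, with orthogonal projection $P$ onto $W^\perp$, such that:
\begin{enumerate}
\item\label{prop:split:count} every ball of radius $\rho$ in $W^\perp$ contains at most $\frac32\exp(4\pi t^2\rho^2/s^2)$ points of $PL$,
\item\label{prop:split:gamma} $\gamma(K,L)\le6+3ts\,\ell(K)+2\bigl(1+\log|PK\cap PL|\bigr)^\alpha$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $W$ to maximise $s^{\dim W}/\covol(L\cap W)$, and put $\Lambda=L\cap W$ and $d=\dim W$.

\pr{prop:split:count} Comparing $W$ with the lattice subspaces that contain it and using \eqref{eq:covol}, we see that all sublattices of $s^{-1}PL$ have covolume at least $1$. The points of $PL$ in a ball of radius $\rho$ lie within distance $2\rho$ of any one of them, so the claim follows from Theorem \ref{thm:RS}.

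\pr{prop:split:gamma} Put $\beta=ts\,\ell(K)$ and $\gamma_1=3(2+\beta)$. We first show that every fibre $F$ of $P$ on $K\cap L$ satisfies
\begin{equation}\label{eq:fibre}
|F|\le\frac{\vol(\gamma_1K\cap W)}{\covol(\Lambda)}.
\end{equation}
This is clear for $d=0$, so let $d\ge1$. Comparing $W$ with the lattice subspaces that it contains, we see that all sublattices of $s\Lambda^*$ have covolume at least $1$. Let $X$ be the random vector in $W$ with density $(ts)^{-d}e^{-\pi\|x\|^2/(ts)^2}$. By Poisson summation and Theorem \ref{thm:RS}, the density of $X$ modulo $\Lambda$ is at most
\[
\frac1{\covol(\Lambda)}\sum_{y\in\Lambda^*}e^{-\pi t^2s^2\|y\|^2}\le\frac{3}{2\covol(\Lambda)}.
\]
The vector $X$ is distributed as the orthogonal projection of $tsG/\sqrt{2\pi}$ to $W$, so Jensen's inequality gives $\E\|X\|_K\le\beta/\sqrt{2\pi}$. Hence $X\in\beta K$ with probability at least $\frac12$, and the image of $\beta K\cap W$ in $W/\Lambda$ has volume at least $\frac13\covol(\Lambda)$. Choose a measurable set $A\subseteq\beta K\cap W$ that maps bijectively onto this image, and fix $x_0\in F$. The sets $A+x-x_0$ with $x\in F$ are disjoint and lie in $(2+\beta)K\cap W$. Therefore $|F|\covol(\Lambda)\le3\vol((2+\beta)K\cap W)$, which implies \eqref{eq:fibre}.

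Now put $\gamma_2=2(1+\log|PK\cap PL|)^\alpha$. By Lemma \ref{lem:few} there is a lattice subspace $W'\supseteq W$ with
\begin{equation}\label{eq:base}
|PK\cap PL|\le\frac{\vol(\gamma_2PK\cap PW')}{\covol(PL\cap PW')}.
\end{equation}
Every point of $\gamma_2PK\cap PW'$ is $Px$ for some $x\in\gamma_2K\cap W'$, and the fibre of $(\gamma_1+\gamma_2)K\cap W'$ over this point contains $x+(\gamma_1K\cap W)$. By Fubini's theorem and \eqref{eq:covol}, $M((\gamma_1+\gamma_2)K,L)$ is at least the product of the right-hand sides of \eqref{eq:fibre} and \eqref{eq:base}, and so it is at least $|K\cap L|$.
\end{proof}

\section{Lower bounds from supports}\label{sec:support}

To bound $\gamma(K,L)$ from below we must control all sublattices of $L$ at once. In this section we will show that, inside $\Z^n$, the single number $\nu_k$ does this. Supports of sublattices were used to bound their covolumes by Haviv--Regev \cite{HR}.

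\begin{proposition}\label{prop:support}
Let $U\subseteq\R^n$ be a subspace, let $L=U\cap\Z^n$, and let $k\ge1$ be an integer. For $p\in[1,2]$ the body $K=\{x:\|x\|_p^p\le k/60\}$ satisfies
\[
M(K,L)\le(2k)^{\nu_k(U)}.
\]
\end{proposition}

\begin{proof}
Let $W$ be a lattice subspace of dimension $d\ge1$. We normalise the Lebesgue measure on $W$ so that $L\cap W$ has covolume $1$. Put $d_0=\min(d,\nu_k(U))$ and $z=\lfloor k/d\rfloor+1$, so that $k/d\le z\le2k$. Call a set of coordinates \emph{independent} if their restrictions to $W$ are linearly independent.

There are pairwise disjoint independent sets $I_1,\dots,I_z$, each of size $d-d_0$. Indeed, suppose that fewer than $z$ of them have been chosen, and that $I$ is an independent set disjoint from these with $|I|<d-d_0$. Then $d_0=\nu_k(U)$, and the subspace of $W$ vanishing on $I$ has dimension $d-|I|>\nu_k(U)$. Its support has more than $k$ elements, while the sets already chosen have at most $(z-1)d\le k$ elements in total. Any unused coordinate in this support can be added to $I$.

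Complete each $I_j$ to an independent set $I_j\cup J_j$ of size $d$, and put
\[
F_j(x)=z\sum_{i\in I_j}|x_i|^p+\sum_{i\in J_j}|x_i|^p .
\]
The projection to the coordinates in $I_j\cup J_j$ is an isomorphism $W\to\R^d$ that maps $L\cap W$ into $\Z^d$. As $\int_\R e^{-|x|^p}dx=2\Gamma(1+1/p)\le2$, we get $\int_We^{-F_j}\le2^dz^{(d_0-d)/p}$. Since the $I_j$ are disjoint, $\frac1z\sum_jF_j(x)\le2\|x\|_p^p$, and H\"older's inequality gives
\[
\int_We^{-2\|x\|_p^p}\,dx\le2^dz^{(d_0-d)/p}.
\]
So the set $\{x\in W:\|x\|_p^p\le d/2\}$ has measure at most $(2e)^dz^{(d_0-d)/p}$. We obtain $K\cap W$ by dilating this set by $(k/(30d))^{1/p}\le(z/30)^{1/p}$. Since $2e<\sqrt{30}\le30^{1/p}$, the measure of $K\cap W$ is at most $z^{d_0/p}\le(2k)^{\nu_k(U)}$.
\end{proof}

\section{The lattices \texorpdfstring{$L_q$}{Lq}}\label{sec:lattices}

In this section $c\ge12$ is a fixed even integer and $q$ is a prime, sufficiently large in terms of $c$. Implied constants may depend on $c$. We put
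\begin{gather*}
r=4c,\qquad u=16c^2,\qquad h=u-c,\qquad Q=q^u,\\
k=Q^{c-4},\qquad\lambda=\sqrt k=Q^{c/2-2},\qquad\omega=Q^{c/2},\qquad m=Q^{4c}.
\end{gather*}
We will construct a lattice $L_q$, in dimension at most $Q^{c+1}$, that has many more vectors of squared norm at most $6\omega Q$ than the bound of Proposition \ref{prop:support}.

The first lemma is a form of the theorem of Kalev--Ta-Shma \cite{KT}. We reproduce their argument, which builds on \cite{GUV,Ko}.

\begin{lemma}\label{lem:jets}
Let $1\le s<D$ and $\Delta\ge1$ be integers with $\Delta D<q$. For $f\in\F_q[X]$ and $y\in\F_q$ put $T_yf=(f(y),f'(y),\dots,f^{(s-1)}(y))$. If $S$ is a set of polynomials of degree less than $D$ with $q|S|<\binom{\Delta+s+1}{s+1}$, then
\[
\sum_{y\in\F_q}\bigl(|S|-|T_yS|\bigr)\le\Delta D\,|S|.
\]
\end{lemma}

\begin{proof}
There is a non-zero $F_0\in\F_q[X,Y_0,\dots,Y_{s-1}]$ of total degree at most $\Delta$ that vanishes at all points $(y,T_yf)$ with $y\in\F_q$ and $f\in S$. As long as $F_i$ involves one of the variables $Y_j$, let $Y_{j_i}$ be the last one that it involves, and put $F_{i+1}=\partial F_i/\partial Y_{j_i}$. Since $\Delta<q$, these polynomials are non-zero, and the sequence ends with a non-zero polynomial in $X$ alone.

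Write $F_i[f]=F_i(X,f,\dots,f^{(s-1)})$, a polynomial of degree less than $\Delta D<q$. For $f\in S$ we have $F_0[f]=0$, so there is an index $i=i(f)$ with $F_0[f]=\dots=F_i[f]=0\ne F_{i+1}[f]$. Call $y$ \emph{regular} for $f$ if $F_{i+1}[f](y)\ne0$. All but at most $\Delta D$ values of $y$ are regular for $f$. It therefore suffices to show that $T_yf\ne T_yg$ whenever $y$ is regular for two distinct polynomials $f,g\in S$.

Suppose that $T_yf=T_yg$. Then $i(f)=i(g)=i$, because $F_{i(f)+1}$ is the first polynomial of the sequence that does not vanish at $(y,T_yf)$. The order $a$ of $g-f$ at $y$ satisfies $s\le a<D<q$, so $(g-f)^{(j)}$ has order exactly $a-j\ge1$ for $j<s$. With $j=j_i$, Taylor expansion gives
\[
F_i[g]-F_i[f]\equiv F_{i+1}[f]\,(g-f)^{(j)}\not\equiv0\pmod{(X-y)^{a-j+1}}.
\]
This contradicts $F_i[f]=F_i[g]=0$.
\end{proof}

For $0\le j\le u$ let $\mathcal P_j$ be the space of polynomials in $\F_q[Z]$ of degree less than $(u-j)u$, and let $V_j$ be its dual space, so that $|V_j|=Q^{u-j}$. For $y\in\F_q$ define a surjective linear map
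\[
\pi_y\colon V_j\to V_{j+1},\qquad(\pi_yv)(g)=v\bigl((Z-y)^ug\bigr).
\]
These maps commute, so for a subset $I\subset\F_q$ with $|I|\le u-j$ we may write $\pi_I\colon V_j\to V_{j+|I|}$ for the composition of the $\pi_y$ with $y\in I$. Fix disjoint sets $J_1,\dots,J_r\subset\F_q$ of size $4c=u/r$, and put
\[
I_a=\bigcup_{b\ne a}J_b,\qquad\varphi_a=\pi_{I_a}\colon V_0\to V_{u-4c}\qquad(a=1,\dots,r).
\]
Note that $|V_h|=Q^c$ and $|V_{u-4c}|=m$.

\begin{lemma}\label{lem:V}
The spaces $V_j$ have the following properties.
\begin{enumerate}
\item\label{lem:V:glue} Let $j\le u-2$ and $y\ne z$. If $x,x'\in V_{j+1}$ satisfy $\pi_zx=\pi_yx'$, then there is a unique $v\in V_j$ with $\pi_yv=x$ and $\pi_zv=x'$.
\item\label{lem:V:product} The map $(\varphi_1,\dots,\varphi_r)\colon V_0\to V_{u-4c}^{\,r}$ is bijective.
\item\label{lem:V:isolated} There is $\eta\ll q^{-1/c}$ with the following property. Let $0\le i\le j\le h+2$, let $I_0\subset\F_q$ have size $i$, and let $S\subseteq V_i$ have size at most $k$. For a uniformly random subset $I\subset\F_q\smallsetminus I_0$ of size $j-i$, the expected number of points that are not isolated in $S$ under $\pi_I$ is at most $\eta|S|$.
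\end{enumerate}
\end{lemma}

\begin{proof}
\pr{lem:V:glue} The subspaces $(Z-y)^u\mathcal P_{j+1}$ and $(Z-z)^u\mathcal P_{j+1}$ of $\mathcal P_j$ intersect in $(Z-y)^u(Z-z)^u\mathcal P_{j+2}$. Counting dimensions, their sum is $\mathcal P_j$. The points $x$ and $x'$ define functionals on these two subspaces that agree on the intersection.

\pr{lem:V:product} By partial fractions, $\mathcal P_0$ is the direct sum of the $r$ subspaces $\prod_{y\in I_a}(Z-y)^u\cdot\mathcal P_{u-4c}$.

\pr{lem:V:isolated} Let $l\le h+1$, and put $D=(u-l)u$ and $s=D-u\ge(c-2)u$. To $v\in V_l$ we attach the polynomial $f_v(X)=v((Z-X)^{D-1})$. Since $q>D$, it determines $v$, and for $b<D$ the value $f_v^{(b)}(y)$ is a fixed non-zero multiple of $v((Z-y)^{D-1-b})$. Hence $\pi_yv=\pi_yv'$ if and only if $T_yf_v=T_yf_{v'}$. For $\Delta=\lfloor q^{1-1/c}\rfloor$ we have $\Delta D<q$ and
\[
\binom{\Delta+s+1}{s+1}\gg q^{(1-1/c)(c-2)u}\ge Q^{c-3}=Qk.
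\]
So Lemma \ref{lem:jets} applies to every subset of $V_l$ of size at most $k$.

Choose the elements of $I$ one at a time. There are at most $u$ steps, and each element is uniform in a set of size at least $q-u$. At each step the size of the image of $S$ therefore drops by at most $\Delta u^2|S|/(q-u)$ on average. We may take $\eta=2\Delta u^3/(q-u)$.
\end{proof}

As $\eta<1$, part \pr{lem:V:isolated} shows in particular that a non-zero function $\mu$ on $V_i$ with $|\supp\mu|\le k$ has $\pi_I\mu\ne0$ for one of the sets $I$ considered there.

Let $\CC$ be the set of pairs $(I,x)$ with $I\subset\F_q$, $|I|=h$ and $x\in V_h$. Since $\binom qh\le Q$, we have $|\CC|\le Q^{c+1}$. Define
\[
\Phi\colon\R^{V_0}\to\R^{\CC},\qquad(\Phi\mu)(I,x)=(\pi_I\mu)(x).
\]
The next lemma is an agreement theorem for sparse signed measures. Arguments of this kind, based on the absence of cancellation in most marginals, go back to the super-assignments of Dinur--Kindler--Raz--Safra \cite{DKRS}.

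\begin{lemma}\label{lem:lift}
Let $U'$ be a subspace of the image of $\Phi$ with $|\supp U'|\le k$. Then $U'=\Phi(\widetilde U)$ for a subspace $\widetilde U\subseteq\R^{V_0}$ with $|\supp\widetilde U|\le k$.
\end{lemma}

\begin{proof}
We work with functions that take values in the dual space $E$ of $U'$. A \emph{family of level $j$} consists of functions $\mu_I\colon V_j\to E$, indexed by the subsets $I\subset\F_q$ of size $j$, such that
\[
\pi_z\mu_{I\cup\{y\}}=\pi_y\mu_{I\cup\{z\}}\qquad(|I|=j-1,\ y,z\notin I,\ y\ne z).
\]
Its \emph{size} is $\sum_I|\supp\mu_I|$. The restrictions of the coordinate functionals to $U'$ form a family of level $h$ and size at most $k$.

We will show that for $1\le j\le h$, every family of level $j$ and size at most $k$ comes from a family of level $j-1$ and size at most $k$, in the sense that $\pi_y\mu_I=\mu_{I\cup\{y\}}$ for $y\notin I$. After $h$ steps this gives a function $V_0\to E$ supported on at most $k$ points. Viewed as a linear map $U'\to\R^{V_0}$, it is a right inverse of $\Phi$, and we take $\widetilde U$ to be its image.

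Fix $I$ of size $j-1$. Put $Y=\F_q\smallsetminus I$, and for $y\in Y$ put $\psi_y=\mu_{I\cup\{y\}}$ and $S_y=\supp\psi_y$. Then
\begin{equation}\label{eq:compatible}
\pi_z\psi_y=\pi_y\psi_z\quad(y\ne z),\qquad\sigma:=\sum_{y\in Y}|S_y|\le k.
\end{equation}
We claim that if \eqref{eq:compatible} holds and $\sigma>0$, then there are $v\in V_{j-1}$ and $a\in E\smallsetminus\{0\}$ such that $\psi_y(\pi_yv)=a$ for at least $\frac34|Y|$ values of $y$.

Consider the triples $(y,x,\{z,z'\})$ with $y,z,z'\in Y$ distinct and $x\in S_y$. Call such a triple \emph{isolated} if $x$ is isolated in $S_y$ under $\pi_z\pi_{z'}$. By Lemma \ref{lem:V}\pr{lem:V:isolated}, a proportion at most $\eta$ of the triples are not isolated. Sort the triples into classes according to the set $\{y,z,z'\}$ and the point $\xi=\pi_z\pi_{z'}x$. Call a class \emph{clean} if each of $y,z,z'$ is the first entry of exactly one of its triples.

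If a class contains an isolated triple, then the function
\[
\pi_z\pi_{z'}\psi_y=\pi_y\pi_{z'}\psi_z=\pi_y\pi_z\psi_{z'}
\]
is non-zero at $\xi$, so each of $y,z,z'$ occurs as a first entry. If such a class is not clean, it therefore has at most two isolated triples and at least two other triples. It follows that a proportion at most $2\eta$ of all triples lie in classes that are not clean. By averaging, we can fix $y$, $x\in S_y$ and $z$ so that $(y,x,\{z,z'\})$ lies in a clean class for at least $(1-2\eta)(|Y|-2)\ge\frac34|Y|$ values of $z'$. Put $a=\psi_y(x)$.

Take one of these $z'$, and let $x'\in S_z$ and $x''\in S_{z'}$ be the points in the other two triples of the class. On the fibre $\pi_{z'}^{-1}(\xi)$, the identity $\pi_z\psi_y=\pi_y\psi_z$ reads $a\,\delta_{\pi_zx}=\psi_z(x')\,\delta_{\pi_yx'}$. Arguing in the same way for the other two pairs of indices, we obtain
\[
\psi_z(x')=\psi_{z'}(x'')=a,\qquad\pi_zx=\pi_yx',\qquad\pi_{z'}x=\pi_yx'',\qquad\pi_{z'}x'=\pi_zx''.
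\]
As the class is clean, $x'$ is the only point of $S_z$ with $\pi_yx'=\pi_zx$, so it does not depend on $z'$. Let $v$ be the point given by Lemma \ref{lem:V}\pr{lem:V:glue} for $x$ and $x'$. The points $\pi_{z'}v$ and $x''$ have the same images under $\pi_y$ and $\pi_z$, so they are equal by the uniqueness in that lemma. Thus $\psi_{z'}(\pi_{z'}v)=a$, which proves the claim.

\medskip

Subtracting $a\,\delta_{\pi_yv}$ from $\psi_y$ for every $y\in Y$ preserves \eqref{eq:compatible} and lowers $\sigma$ by at least $\frac34|Y|-\frac14|Y|=\frac12|Y|$. Repeating this until $\sigma=0$, we find $\mu_I\colon V_{j-1}\to E$ with $\pi_y\mu_I=\mu_{I\cup\{y\}}$ for all $y\in Y$ and
\[
|\supp\mu_I|\le\frac{2}{q-u}\sum_{y\in Y}|\supp\mu_{I\cup\{y\}}|.
\]
Summing over $I$, the supports of the new functions have total size at most $2jk/(q-u)\le k$. They form a family of level $j-1$, since for $|I'|=j-2$ both $\pi_z\mu_{I'\cup\{y\}}$ and $\pi_y\mu_{I'\cup\{z\}}$ equal $\mu_{I'\cup\{y,z\}}$.
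\end{proof}

We now introduce the equations and the randomness. Put
\[
H=\{\mu\in\R^{V_0}:\ \varphi_a\mu=0\text{ for }a=1,\dots,r\},\qquad\rho=(m\lambda Q)^{-r/2}.
\]
Let $\Omega\subseteq\CC$ contain each element independently with probability $\rho^{1/\binom qh}$, and let
\[
U_\Omega=\{x\in\Phi(H):\ \supp x\subseteq\Omega\}.
\]

\begin{lemma}\label{lem:nullity}
We have $\E\,(2k)^{\nu_k(U_\Omega)}\le2\,(2k)^{\lambda}$.
\end{lemma}

\begin{proof}
For $S\subseteq V_0$, a \emph{block} of $S$ is a non-empty fibre of one of the maps $\varphi_a|_S$. Let $G(S)$ be the graph on $S$ whose edges are the blocks of size two. Call $S$ \emph{thin} if $|S|\le k$, every block has at least two points, and every component of $G(S)$ has at most $\lambda$ points. Say that $S$ \emph{survives} if $(I,\pi_Ix)\in\Omega$ whenever $|I|=h$ and $x$ is isolated in $S$ under $\pi_I$. The empty set is thin and survives. Let $\sigma^*$ be the largest size of a surviving thin set. We first show that
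\begin{equation}\label{eq:nullity}
\nu_k(U_\Omega)\le\lambda+\sigma^*.
\end{equation}

Let $U'\subseteq U_\Omega$ have support of size at most $k$, and let $\widetilde U$ be given by Lemma \ref{lem:lift}. If $\mu\in\widetilde U$, then $\Phi\mu\in\Phi(H)$, so $\pi_I\mu=0$ for all $I\supseteq I_a$ of size $h$. Since $\varphi_a\mu$ is supported on at most $k$ points, it vanishes by the remark after Lemma \ref{lem:V}. Thus $\widetilde U\subseteq H$.

Let $U''$ be any subspace of $\widetilde U$ and put $S=\supp U''$. As $U''\subseteq H$, no block of $S$ is a single point, and $\mu(x)=-\mu(x')$ for every $\mu\in U''$ and every edge $\{x,x'\}$ of $G(S)$. The set $S$ survives, because $(\Phi\mu)(I,\pi_Ix)=\mu(x)$ when $x$ is isolated under $\pi_I$, and $\mu(x)\ne0$ for some $\mu\in U''$. If $S$ is not thin, then $G(S)$ has a component with more than $\lambda$ points. The functions in $U''$ that vanish at one point of this component form a subspace of codimension one, and they vanish on the whole component. Starting from $\widetilde U$, after at most $k/\lambda=\lambda$ such steps we reach a subspace with thin support. Its dimension is at most $\sigma^*$, and \eqref{eq:nullity} follows.

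\medskip

Next we count the thin sets of size $\sigma\ge1$. Number their points from $1$ to $\sigma$. There are at most $k^\sigma$ possibilities for the partition into components, and by Lemma \ref{lem:V}\pr{lem:V:product} it remains to specify the values of each $\varphi_a$. For each point we record whether its block for $\varphi_a$ has size two and whether the point comes first in that block, which gives at most $4^\sigma$ possibilities. For the first point of a block we give its value, in at most $m$ ways. For any other point we name the first point of its block, in at most $\lambda$ ways if the block has size two and at most $k$ ways otherwise. A block of size two thus contributes a factor $m\lambda$. As $k^4\le m$, a block of size $j\ge3$ contributes $mk^{j-1}\le m^{j/2}$. So there are at most
\[
\bigl(4^rk\,(m\lambda)^{r/2}\bigr)^\sigma
\]
thin sets of size $\sigma$.

By Lemma \ref{lem:V}\pr{lem:V:isolated}, the survival of such a set requires at least $(1-\eta)\binom qh\sigma$ specified elements of $\CC$ to lie in $\Omega$. Since $\eta\log(1/\rho)\ll q^{-1/c}\log q$, this has probability at most $\rho^{(1-\eta)\sigma}\le(2\rho)^\sigma$. Using $Q^{r/2}=k^2Q^8$, we conclude that
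\[
\Pr(\sigma^*=\sigma)\le\bigl(2\cdot4^rk\,Q^{-r/2}\bigr)^\sigma\le(4k)^{-\sigma}.
\]
Hence $\E\,(2k)^{\sigma^*}\le\sum_{\sigma\ge0}2^{-\sigma}=2$, and \eqref{eq:nullity} finishes the proof.
\end{proof}

\begin{lemma}\label{lem:many}
Let $N_\Omega$ be the number of $x\in U_\Omega\cap\Z^\CC$ with $\|x\|^2\le6\omega Q$. Then $\E\,N_\Omega\ge Q^{2c\omega}$.
\end{lemma}

\begin{proof}
A \emph{configuration} consists of points $x_1,\dots,x_\omega\in V_0$ such that $\varphi_a(x_1),\dots,\varphi_a(x_\omega)$ are distinct for each $a$, together with permutations $\tau_3,\dots,\tau_r$ of $\{1,\dots,\omega\}$. By Lemma \ref{lem:V}\pr{lem:V:product} there are at least $(m/2)^{r\omega}(\omega!)^{r-2}$ configurations. Let $\tau_1$ be the identity and let $\tau_2$ be a fixed permutation without fixed points. Define $x_i'\in V_0$ by $\varphi_a(x_i')=\varphi_a(x_{\tau_a(i)})$ for all $a$, and put
\[
\mu^+=\sum_i\delta_{x_i},\qquad\mu^-=\sum_i\delta_{x_i'},\qquad\mu=\mu^+-\mu^-.
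\]
Then $\mu\in H$. No $x_i'$ equals any $x_j$, because $\tau_1(i)\ne\tau_2(i)$. So $\mu$ determines the sets $\{x_i\}$ and $\{x_i'\}$, and an ordering of the first set then determines the configuration. Each $\mu$ therefore arises from at most $\omega!$ configurations. Distinct functions $\mu$ have distinct images $\Phi\mu$, since their difference is supported on at most $4\omega\le k$ points.

Choose a configuration uniformly at random, and fix $I$ of size $h$. For $i\ne j$, each of $x_i-x_j$ and $x_i'-x_j'$ is uniform among the $(m-1)^r\ge\frac12|V_0|$ points at which no $\varphi_a$ vanishes. It therefore lies in the kernel of $\pi_I$ with probability at most $2Q^{-c}=2\omega^{-2}$. As $\pi_I\mu^+$ and $\pi_I\mu^-$ are non-negative,
\[
\E\|\pi_I\mu\|^2\le\E\|\pi_I\mu^+\|^2+\E\|\pi_I\mu^-\|^2\le2(\omega+2)\le3\omega.
\]
There are at most $Q$ sets $I$, so at least half of the configurations have $\|\Phi\mu\|^2\le6\omega Q$.

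Each $\Phi\mu$ is an integer vector with at most $2\omega\binom qh$ non-zero coordinates, so it lies in $U_\Omega$ with probability at least $\rho^{2\omega}$. Using $\omega!\ge(\omega/e)^\omega$ and $\omega=\lambda Q^2$, we get
\[
\E\,N_\Omega\ \ge\ \frac12\Bigl(\rho^2\Bigl(\frac m2\Bigr)^r\Bigl(\frac\omega e\Bigr)^{r-3}\Bigr)^\omega\ \ge\ \frac12\Bigl(\frac{Q^r}{(2e)^r\omega^3}\Bigr)^\omega=\frac12\Bigl(\frac{Q^{5c/2}}{(2e)^r}\Bigr)^\omega\ \ge\ Q^{2c\omega}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:lattice}
There is a subspace $U\subseteq\R^\CC$ such that the lattice $L_q=U\cap\Z^\CC$ has at least $e^\omega(2k)^{\nu_k(U)}$ vectors of squared norm at most $6\omega Q$.
\end{proposition}

\begin{proof}
We have $2(2k)^\lambda\le Q^{c\omega}$ and $e^\omega\le Q^{c\omega}$. By Lemmas \ref{lem:nullity} and \ref{lem:many}, the random variable $N_\Omega-e^\omega(2k)^{\nu_k(U_\Omega)}$ has non-negative expectation. We take $U=U_\Omega$ for a set $\Omega$ at which it is non-negative.
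\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Fix an even $c\ge12$ with $(c/2-5)/(c+1)>\frac12-\varepsilon$. In the notation of Section \ref{sec:lattices}, let $q$ be the largest prime with $Q^{c+1}\le n$. By Bertrand's postulate, $Q\gg_cn^{1/(c+1)}$. Adding zero coordinates, we regard the subspace $U$ and the lattice $L=L_q$ of Proposition \ref{prop:lattice} as lying in $\R^n$. Put $R=6\omega Q$. For large $n$,
\[
\omega\ \ge\ \frac{k}{60R}=\frac{Q^{c/2-5}}{360}\ \ge\ n^{1/2-\varepsilon}.
\]
Thus $n^{(1/2-\varepsilon)/p}K\subseteq\{x:\|x\|_p^p\le k/60\}$, and Proposition \ref{prop:support} gives
\[
M\bigl(n^{(1/2-\varepsilon)/p}K,L\bigr)\le(2k)^{\nu_k(U)}.
\]
On the other hand, $\|x\|_p^p\le\|x\|^2$ for $x\in\Z^n$, so $|K\cap L|\ge e^\omega(2k)^{\nu_k(U)}$ by Proposition \ref{prop:lattice}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
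If $L$ has rank at most one, then $\gamma(K,L)\le2$. Passing to the span of $L$, we may therefore assume that $L$ has full rank $n\ge2$. We use Proposition \ref{prop:split}.

\pr{thm:upper:ball} After scaling, $K$ is the unit ball, so $\ell(K)\le\sqrt n$. Part \pr{prop:split:count} of the proposition gives $\log|PK\cap PL|\ll1+t^2/s^2$, and part \pr{prop:split:gamma} gives
\[
\gamma(K,L)\ll1+ts\sqrt n+t/s .
\]
We take $s=n^{-1/4}$.

\pr{thm:upper:sym} By Theorem \ref{thm:convex}\pr{thm:convex:position} we may assume $\ell(K)\ell^*(K)\ll n\log n$. Cover $K$ as in Theorem \ref{thm:convex}\pr{thm:convex:cover} by balls of radius $\rho=(s\,\ell^*(K)/t)^{1/2}$. Their projections cover $PK$, so part \pr{prop:split:count} of the proposition gives $\log|PK\cap PL|\ll1+t\,\ell^*(K)/s$. Hence
\[
\gamma(K,L)\ll1+ts\,\ell(K)+t\,\ell^*(K)/s .
\]
For $s=(\ell^*(K)/\ell(K))^{1/2}$ the right-hand side is $\ll t\sqrt{n\log n}$.
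\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The bodies and lattices of Theorem \ref{thm:lower} have $\gamma(K,L)\ge n^{(1/2-\varepsilon)/p}$. Taking $p=2$ and $p=1$, we get $\gb(n)\ge n^{1/4-\varepsilon/2}$ and $\gs(n)\ge n^{1/2-\varepsilon}$ for every $\varepsilon>0$ and all large $n$. Theorem \ref{thm:upper} gives the matching upper bounds.
\end{proof}

\end{document}
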